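\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\bp{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{Finite energy connections and algebraic vector bundles on quasi-projective K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a K\"ahler metric of finite volume on a Zariski open subset of a projective manifold, bounded below by a multiple of the Fubini-Study metric. We prove that every Hermitian holomorphic vector bundle with square integrable curvature is algebraic, and we describe its regular sections in terms of the Hermitian metric. No model for the K\"ahler metric is assumed at the boundary, the boundary may have any singularities, and the connection need not satisfy a Yang-Mills equation. The result extends to K\"ahler currents on normal projective varieties. The exponent two is optimal.
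\end{abstract}
\tableofcontents

\section{Introduction}
Let $X$ be an irreducible normal projective variety of dimension $n\geq2$ with Fubini-Study form $\omega_X$, and let $U\subset X_{\rm reg}$ be a non-empty Zariski open set. Let $\omega$ be a K\"ahler metric on $U$ such that, for some $c>0$,
\begin{equation}\label{metric}
\omega\geq c\,\omega_X,\qquad \int_U\omega^n<\infty .
\end{equation}
A Hermitian holomorphic vector bundle $(E,h)$ over $U$ has \emph{finite energy} if the curvature of its Chern connection satisfies
\begin{equation}\label{energy}
\int_U|F_h|_\omega^2\,\omega^n<\infty .
\end{equation}
Holomorphic bundles on $U$ are often transcendental. The problem studied in this paper is whether finite energy forces $E$ to be algebraic, and in particular to extend to a coherent sheaf on $X$.

This problem comes from three directions. The first is the theory of Cornalba-Griffiths \cite{CG}, Simpson \cite{Simpson} and Mochizuki \cite{Mochizuki} (see also \cite{FFO}). It extends $E$ across a normal crossing divisor when the curvature is \emph{bounded} with respect to a Poincar\'e metric. For a smooth divisor, Biquard \cite{Biquard97} replaced the pointwise bound by an $L^p$ bound with $p$ large.

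The second is gauge theory, where the natural hypothesis is (\ref{energy}). When $\omega$ is smooth across the boundary, Bando-Siu \cite{BS} proved the extension across sets of complex codimension two, and Shevchishin \cite{Shev} proved a theorem of Thullen type. The case of a smooth curve in a surface was treated by Biquard \cite{Biquard96} and Li-Narasimhan \cite{LN}, following Sibner-Sibner \cite{SS}.

The third is the Kobayashi-Hitchin correspondence for singular varieties and singular K\"ahler metrics \cite{CW,Chen,Jinnouchi}. Here an extension theorem is needed to pass from a connection back to a sheaf. Chen \cite{Chen} points out the lack of such a theorem on normal varieties, and obtains the complete correspondence for varieties smooth in codimension two.

These extension results use the explicit form of $\omega$ near $X\setminus U$. Our goal is to treat all metrics satisfying (\ref{metric}). For these one has no curvature bound and no Sobolev inequality. To state the result, we say that a holomorphic section $s$ of $E$ over a Zariski open set $U'\subset U$ has \emph{finite area} if
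$$\int_{U'}\big|dd^c\log(1+|s|_h^2)\big|_{\omega_X}\,\omega_X^n<\infty .$$

The following conventions are in force throughout.
\begin{itemize}
\item We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bp$, $\Theta_h=\frac{\sqrt{-1}}{2\pi}F_h$ and $\gamma(h)=-\frac12\tr(\Theta_h\wedge\Theta_h)$. If $\alpha$ is K\"ahler and $\Theta_h\wedge\alpha^{n-1}=0$, then $\gamma(h)\wedge\alpha^{n-2}=c_n|\Theta_h|_\alpha^2\alpha^n$ with $c_n>0$.
\item A form has \emph{finite mass} if it is integrable for the Fubini-Study metric.
\item $Y=X\setminus\{\sigma=0\}$ denotes a non-empty subset of $U$, where $\sigma$ is a homogeneous polynomial. We put $t=-\log\|\sigma\|^2$, normalized so that $t\geq1$. Then $\omega_0=dd^ct$ is a multiple of $\omega_X$.
\item When $X=\P^n$ we write $W=\P^n\setminus D$ in place of $Y$. We then assume that $D=\{\sigma=0\}$ is reduced and contains a hyperplane, so that $W\subset\C^n$.
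\end{itemize}

\begin{thm}\label{main}
Suppose $X$ is smooth, $\omega$ satisfies (\ref{metric}), and $(E,h)$ has finite energy. Then $E$ has the structure of an algebraic vector bundle on $U$ whose regular sections, over any Zariski open subset, are exactly the holomorphic sections of finite area. In particular $E$ extends to a reflexive sheaf on $X$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item To our knowledge this is new already for the Poincar\'e metric on the complement of a normal crossing divisor.
\item The exponent in (\ref{energy}) cannot be lowered, and the lower bound in (\ref{metric}) cannot be dropped. See Section \ref{examples}.
\item The theorem is global, unlike most of the results quoted above. We do not prove a local version, or norm estimates at the singular points of the boundary.
\end{itemize}
\end{rmk}

When $X$ is smooth, (\ref{metric}) and the Skoda-El Mir theorem show that $\omega$ extends to a closed positive current on $X$. Hence on $U$ we have
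\begin{equation}\label{potential}
\omega=\theta+dd^c\varphi,\qquad -C\omega_X\leq\theta\leq C\omega_X,\qquad\varphi\leq0,
\end{equation}
with $\theta$ and $\varphi$ smooth. On a singular variety (\ref{potential}) holds for K\"ahler currents with local potentials. So Theorem \ref{main} is a special case of the following.

\begin{thm}\label{thm2}
The conclusion of Theorem \ref{main} holds for every normal projective variety $X$, provided that $\omega$ satisfies (\ref{metric}) and (\ref{potential}).
\end{thm}

We now describe the proof. The main point is that finiteness of the energy can be transferred from one K\"ahler metric to another, at the price of changing $h$ by a factor too small to affect the growth of sections. We solve Donaldson's Dirichlet problem \cite{Donaldson92} on an exhaustion, and we bound the energy of the solutions by a weighted Chern-Weil formula. The error term in this formula is a Donaldson functional divided by the height $T$ of the exhaustion. It involves $\omega$, which is out of our control. We overcome this by adding a small multiple $\epsilon_T\omega$ to the background metric. The minimizing property of the solution then bounds the error, and $\epsilon_T$ can be chosen to tend to zero. See Proposition \ref{change}.

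After projecting to $\P^n$ and restricting to planes, we make a second transfer, to an orbifold metric with very small cone angles. For a suitable twist of $E$, the holonomy around the boundary gives a Hardy inequality with a large constant. This allows us to solve the $\bp$-equation, and to extend sections of given growth from almost every line to the plane. In higher dimensions the spaces of sections on lines then vary rationally along almost every pencil, and this produces enough global sections.

Several of the tools have earlier sources. Limit holonomy goes back to Sibner-Sibner \cite{SS}, and small cone angles were used in gauge theory by Kronheimer-Mrowka \cite{KM}. Slicing by surfaces, where $L^2$ curvature is absorbed by the Sobolev inequality, is a method of Bando-Siu \cite{BS}. Computing the orders of sections by means of a comparison metric at small logarithmic distance is a technique used by Chen-Sun \cite{CS} at isolated singularities.

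\section{Preliminaries}

\subsection{Growth of sections along lines}
First let $(E,h)$ be defined on $\{0<|z|\leq1\}$, with $\int|\Theta_h|<\infty$. Write $\langle f\rangle_r$ for the mean of $f$ on $\{|z|=r\}$. Let $P\geq0$ be the Green potential with $dd^cP=-|\Theta_h|$. There is no atom at $0$, so $\langle P\rangle_r=o(|\log r|)$. For a holomorphic section $s$ and $a\in\mathbb R$, put $L_a=\log^+(|z|^{2a}|s|^2)$. We say that $s$ has \emph{order at most $a$} if $L_a\leq P+C$ near $0$.

\begin{lem}\label{disc}
The section $s$ has order at most $a$ if and only if $\liminf_{r\to0}\langle L_a\rangle_r/|\log r|=0$. It has finite order if and only if $\liminf_{r\to0}\langle L_0\rangle_r/|\log r|<\infty$.
\end{lem}
\begin{proof}
The conditions are clearly necessary. Since $dd^cL_a\geq-|\Theta_h|$, the function $(L_a-P)^+$ is subharmonic, and its means are convex in $\log r$. Under the first condition these means are therefore bounded. Under the second, with $a=0$, they are $O(|\log r|)$. The mean value inequality on discs of radius $|z|/2$ turns both bounds into pointwise bounds.
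\end{proof}

We record three consequences. If $s$ has order at most $a'$ for all $a'>a$, then it has order at most $a$. If $dd^c\log(1+|s|^2)$ has finite mass, then $s$ has finite order, by Jensen's formula. Finally, the pairing of sections of finite order of $E$ and $E^*$ is meromorphic at $0$.

Now let $(E,h)$ be a bundle on $W=\P^n\setminus D$ whose curvature has finite mass, and fix $x\in W$. Let $\beta_x$ be the pull-back of the Fubini-Study form under projection from $x$. By Crofton's formula, the average of the $k$-planes through $x$ is the current $\beta_x^{n-k}$, which is bounded near $D$. So a smooth form of finite mass on $W$ has finite mass on almost every $k$-plane through $x$. Moreover, almost every line $\ell$ through $x$ meets $D$ transversally at smooth points. For these lines we define
$$V_\ell(a)=\{s\in H^0(\ell\cap W,E): s\text{ has order at most $a$ at each point of }\ell\cap D\}.$$

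\begin{defi}
A section $s\in H^0(W,E)$ is \emph{moderate} if it has finite order on almost every line in $\P^n$. Two metrics $h$ and $H$ on a bundle over $Y$ are \emph{close} if $v=|\log(h^{-1}H)|$ satisfies
\begin{equation}\label{close}
\int_{\{t<R\}}v\,(dt\wedge d^ct+\omega_0)\wedge\omega_0^{n-1}=o(R^2)\qquad\text{as }R\to\infty .
\end{equation}
\end{defi}

\begin{lem}\label{lines}
Let $h$ and $H$ be close metrics over $W$ whose curvatures have finite mass. For every $x\in W$ and almost every line $\ell$ through $x$, the following hold.
\begin{enumerate}
\item[(1)] The spaces $V_\ell(a)$ are the same for $h$ and $H$.
\item[(2)] The union of these spaces generates $E$ at every point of $\ell\cap W$.
\end{enumerate}
\end{lem}
\begin{proof}
Near a puncture, $dt\wedge d^ct$ is comparable to $|z|^{-2}$ times the area form. By Crofton's formula and Fatou's lemma, (\ref{close}) gives $\liminf\langle v\rangle_r/|\log r|=0$ at each puncture of almost every line. Changing the metric changes $L_a$ by at most $v$, so (1) follows from Lemma \ref{disc}.

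For (2), view $\ell\cap W$ as $\C$ minus a finite set, with coordinate $u$. Choose a smooth integrable form $\chi\geq|\Theta_h|$ on it, and a subharmonic function $p\leq C\log(2+|u|)$ on $\C$ with $dd^cp=\chi$. Then $he^{-p}$ is semipositive. H\"ormander's theorem gives a section with any prescribed value at a given point, such that $|s|^2e^{-p}(1+|u|^2)^{-3}$ is integrable. By concavity of the logarithm and Lemma \ref{disc}, this section has finite order.
\end{proof}

\subsection{Estimates for the Dirichlet problem}\label{dirichlet}
\begin{thm}[Donaldson \cite{Donaldson92}]
Let $E$ be a holomorphic bundle over a compact connected K\"ahler manifold $(\overline\Omega,\alpha)$ with non-empty smooth boundary. Every smooth Hermitian metric on $E|_{\partial\Omega}$ extends to a unique smooth metric $H$ over $\overline\Omega$ with $\Theta_H\wedge\alpha^{n-1}=0$.
\end{thm}

Let $(E,h)$ be a bundle on $Y$ and $\alpha$ a K\"ahler metric on $Y$. Fix concentric coordinate balls $B\Subset B'\Subset Y$ and a smooth exhaustion function $\tilde t\geq0$. For a large regular value $T$, put
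$$\Omega=\{\tilde t<T\}\setminus\overline B,\qquad\tau=1-\tilde t/T .$$
Let $H=he^S$ be the solution on $\Omega$ with boundary value $h$. Extend $v=|S|$ by zero to a Lipschitz function on $Y$. Let $\Theta_\lambda$ be the curvature form of $he^{\lambda S}$, and put $\mathcal R=\int_0^1\tr(S\Theta_\lambda)\,d\lambda$. For a closed real $(1,1)$-form $\beta$, define
$$M(\beta)=\int_\Omega\mathcal R\wedge\beta\wedge\alpha^{n-2},\qquad \mathcal D(\beta)=\int_\Omega dv\wedge d^cv\wedge\beta\wedge\alpha^{n-2}.$$
Thus $M(\alpha)$ is Donaldson's functional \cite{Donaldson85}.

\begin{lem}\label{basic}
Let $\beta$ be a K\"ahler form on $Y$.
\begin{enumerate}
\item[(1)] $M(\alpha)\leq0$, and $M(\beta)\geq\frac12\mathcal D(\beta)-\int v\,|\Theta_h\wedge\beta\wedge\alpha^{n-2}|$.
\item[(2)] $dd^cv\wedge\beta\wedge\alpha^{n-2}\geq-1_\Omega\,|(\Theta_H-\Theta_h)\wedge\beta\wedge\alpha^{n-2}|$ weakly on $Y$.
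\item[(3)] If $\Phi$ is smooth and plurisubharmonic, with $|\Phi|\leq A$ on $\Omega$, then
$$\int v^2\,dd^c\Phi\wedge\beta\wedge\alpha^{n-2}\leq3A\,\mathcal D(\beta).$$
\item[(4)] With $C$ depending only on $h$ and $\alpha$ near $\overline{B'}$, and locally uniform in $\alpha$,
$$c_n\int_\Omega\tau|\Theta_H|_\alpha^2\alpha^n\leq\int_\Omega|\gamma(h)\wedge\alpha^{n-2}|-\frac{M(dd^c\tilde t)}T+C\Big(1+\int_{B'}v\,\omega_0^n\Big)^2 .$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $\partial_\lambda$ be the $(1,0)$ part of the Chern connection of $he^{\lambda S}$. Then $\dot\Theta_\lambda=\frac{\sqrt{-1}}{2\pi}\bp\partial_\lambda S$. It follows that $\gamma(H)-\gamma(h)=dd^c\mathcal R$, and that
\begin{equation}\label{convex}
\tr(S\dot\Theta_\lambda)=-\tfrac12dd^cv^2+\tfrac{\sqrt{-1}}{2\pi}\tr(\partial_\lambda S\wedge\bp S)\geq-\tfrac12dd^cv^2+dv\wedge d^cv .
\end{equation}
For the inequality, diagonalize $S$ at a point, with eigenvalues $s_i$. On a tangent vector $\xi$, the trace is $\sum e^{\lambda(s_i-s_j)}|(\nabla_{\bar\xi}S)_{ij}|^2$, whereas $v\nabla_{\bar\xi}v=\sum s_i(\nabla_{\bar\xi}S)_{ii}$.

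Put $m_\beta(\lambda)=\int\tr(S\Theta_\lambda)\wedge\beta\wedge\alpha^{n-2}$. Since $v^2$ vanishes to second order on $\partial\Omega$, (\ref{convex}) gives $m_\beta'\geq\mathcal D(\beta)$. Together with $m_\alpha(1)=0$, this proves (1).

Integrating (\ref{convex}) in $\lambda$ gives $v\,dd^cv\geq-\tr(S(\Theta_H-\Theta_h))$ where $v>0$. Composing $v$ with convex functions which vanish near $0$ and approximate the identity, we obtain (2).

For (3), let $w=2A-\Phi\in[A,3A]$ and $\Psi=\beta\wedge\alpha^{n-2}$. Then
$$\int\frac{v^2}w\,dd^c\Phi\wedge\Psi=\int\Big(2\frac vw\,dv\wedge d^cw-\frac{v^2}{w^2}\,dw\wedge d^cw\Big)\wedge\Psi\leq\mathcal D(\beta).$$

For (4), integrate $\tau\,dd^c\mathcal R\wedge\alpha^{n-2}$ by parts. The form $\mathcal R$ vanishes on $\partial\Omega$ and $\tau$ vanishes on the outer boundary. So the only boundary term is the integral of $\tau\,d^c\mathcal R\wedge\alpha^{n-2}$ over $\partial B$. Write $S=fJ$, where $f$ is a defining function of $\partial B$. Along $\partial B$ we have $d^c\mathcal R=d^cf\wedge\int_0^1\tr(J\Theta_\lambda)d\lambda$, and $\Theta_\lambda=\Theta_h-\lambda J\,dd^cf$ on the complex tangent spaces. The boundary term is therefore at most $C\sup_{\partial B}(|J|+|J|^2)$ in absolute value. By (2) with $\beta=\alpha$, we have $\Delta_\alpha v\geq-C$ on $B'$. The mean value inequality bounds $v$ by $C(1+\int_{B'}v\,\omega_0^n)$ on an intermediate ball. Since $v=0$ on $\partial B$, a barrier gives the same bound for $|J|$.
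\end{proof}

\begin{lem}\label{limit}
Let $T\to\infty$ along a sequence, and let $\alpha=\alpha_T$ converge locally smoothly to a K\"ahler metric $\alpha_\infty$. Suppose that $\int\tau|\Theta_H|^2_\alpha\alpha^n\leq C$. Suppose also that for each regular value $R$ of $t$,
\begin{equation}\label{means}
\limsup_T\int_{\{t<R\}}v\,\omega_0^n\leq C,\qquad\limsup_T\int_{\{t=R\}}v\,d^ct\wedge\omega_0^{n-1}\leq R\,\epsilon(R),
\end{equation}
where $C$ is independent of $R$ and $\epsilon(R)\to0$. Then $E$ has a smooth metric $H$ over $Y$, close to $h$, which has finite energy for $\alpha_\infty$ and satisfies $\Theta_H\wedge\alpha_\infty^{n-1}=0$ outside a compact set.
\end{lem}
\begin{proof}
By Lemma \ref{basic}(2) and the mean value inequality, $v$ is locally uniformly bounded. Hermitian-Einstein metrics which are uniformly equivalent to a fixed metric satisfy interior estimates of all orders \cite{BS}. So a subsequence converges smoothly on $Y\setminus\overline B$. We interpolate between the limit and $h$ near $\overline B$. The energy is finite by Fatou's lemma, and (\ref{means}) gives (\ref{close}).
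\end{proof}

\subsection{Small cone angles and a Hardy inequality}\label{cone}
In this subsection $W\subset\P^2$. Let $Z\to\P^2$ be a composition of blow-ups over the singular points of $D$, such that $Z\setminus W=D_1\cup\dots\cup D_m$ has simple normal crossings. We call the non-exceptional components \emph{strict}. Fix defining sections $\sigma_i$ of $D_i$ with smooth norms. Fix also a finite cover of $Z$ by bidiscs, each relatively compact in a chart in which the boundary is a union of coordinate axes.

For an integer $N\geq2$, we make $Z$ into an orbifold by replacing each boundary coordinate $z$ by $\zeta=z^{1/N}$. Let $\alpha$ be a smooth orbifold K\"ahler metric, and let $G$ be a bundle on $W$ with a unitary connection whose curvature $F$ is in $L^2$. All norms here are taken with respect to $\alpha$. Let $\mathcal H$ be the closure of $C_c^\infty(W,G)$ in the $W^{1,2}$ norm. By the Kato and Sobolev inequalities in real dimension four, for every function $V\in L^2$ and every $\epsilon>0$,
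\begin{equation}\label{form}
\int V|\psi|^2\leq\epsilon\|\nabla\psi\|^2+C\|\psi\|^2\qquad(\psi\in\mathcal H),
\end{equation}
where $C$ does not depend on the connection.

Consider one of the bidiscs, with orbifold coordinates $(\zeta,w)$, $D_i=\{\zeta=0\}$ and $\zeta=re^{\sqrt{-1}\vartheta}$. Write the eigenvalues of the holonomy around the circle with given $(r,w)$, traversed once in $z$, as $e^{2\pi\sqrt{-1}\mu}$. We call the numbers $\mu\in\mathbb R/\Z$ its \emph{exponents}.

\begin{lem}\label{holonomy}
As $r\to0$, the exponents converge for almost every $w$ to a limit independent of $w$. The set $\mathcal B$ of those $(r,w)$ at which they are not within $1/N$ of the limit satisfies $\int_{\mathcal B}r^{-3}\,dr\,dA(w)<\infty$.
\end{lem}
\begin{proof}
Let $p(r,w)$ be the vector of traces of the first $\rk G$ powers of the holonomy. The variation formula for holonomy gives $|\nabla p|\leq Cr\oint|F|\,d\vartheta$. Hence
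$$\int|\nabla p|^2\,r^{-1}dr\,dA\leq C\|F\|^2 .$$
So $p(r,\cdot)$ converges, almost everywhere and in $L^2$, to some $p_0$. Also $\|\nabla_wp(r,\cdot)\|\to0$ along a sequence of radii, so $p_0$ is constant. The one-dimensional Hardy inequality gives
$$\int|p-p_0|^2\,r^{-3}dr\,dA\leq\int|\partial_rp|^2\,r^{-1}dr\,dA<\infty .$$
Finally, $|p-p_0|$ is bounded below on $\mathcal B$.
\end{proof}

We call $G$ \emph{non-resonant} if all limit exponents, for all the bidiscs and all $D_i$, are at distance at least $5m/N$ from $\Z$.

\begin{prop}\label{agmon}
Suppose $G$ is non-resonant and $A$ is a bounded endomorphism of $G$. If $\psi\in L^2$ is smooth on $W$ and $\nabla^*\nabla\psi=A\psi$, then $\psi\in\mathcal H$ and $\sup|\psi|\leq C\|\psi\|$.
\end{prop}
\begin{proof}
Put $\rho_i=\|\sigma_i\|^{1/N}$, $\rho=\prod\rho_i$ and $g=|\nabla\log\rho|$. Note that $|\nabla\rho|$ is bounded. We first claim that
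\begin{equation}\label{hardy}
4\int g^2|\phi|^2\leq\|\nabla\phi\|^2+C\|\phi\|^2\qquad(\phi\in C_c^\infty(W,G)).
\end{equation}
On a circle outside $\mathcal B$, the exponents are at distance at least $4m/N$ from $\Z$. Since $\arg z=N\vartheta$, Fourier expansion gives $\oint|\nabla_\vartheta\phi|^2\geq16m^2\oint|\phi|^2$. The $\Z/N$ symmetry makes $\partial_\zeta$ and $\partial_w$ orthogonal along $\zeta=0$. Thus $|\partial_\vartheta|\,|\nabla\log\rho_i|\to1$ uniformly as $r\to0$. Also $|\partial_\vartheta|$ and the volume density are constant on small circles up to a factor $1+o(1)$. By Lemma \ref{holonomy}, $r^{-2}1_{\mathcal B}\in L^2$. Using a partition of unity $\sum\chi_\nu^2=1$, we obtain
$$16m^2\int|\nabla\log\rho_i|^2|\phi|^2\leq2\|\nabla\phi\|^2+\int V|\phi|^2,\qquad V\in L^2 .$$
Now $g^2\leq m\sum|\nabla\log\rho_i|^2$, and (\ref{hardy}) follows from (\ref{form}).

The rest is the usual argument of Agmon type. For a Lipschitz function $\chi$ with compact support in $W$,
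\begin{equation}\label{cutoff}
\|\nabla(\chi\psi)\|^2\leq\int|\nabla\chi|^2|\psi|^2+C\|\chi\psi\|^2 .
\end{equation}
Take $\chi=\min\{1,(\rho-\epsilon)^+/\epsilon'\}$. Then
$$|\nabla\chi|^2\leq2g^2\chi^2+2(\epsilon/\epsilon')^2g^2\,1_{\{\rho>\epsilon\}}.$$
For fixed $\epsilon'$, the last term is uniformly bounded and tends to zero pointwise as $\epsilon\to0$. Combine (\ref{hardy}) and (\ref{cutoff}), let $\epsilon\to0$, and then let $\epsilon'\to0$. This gives $g\psi\in L^2$.

Next take $\epsilon'=\epsilon$, so that $|\nabla\chi|\leq2g$. By (\ref{cutoff}), the sections $\chi\psi$ are bounded in $\mathcal H$, and hence $\psi\in\mathcal H$. We may now test the equation against $\min(|\psi|,k)^p\psi$, and Moser iteration gives the sup bound.
\end{proof}

\section{Proof of the main results}

\subsection{Changing the K\"ahler metric}
\begin{prop}\label{change}
Under the hypotheses of Theorem \ref{thm2}, $E|_Y$ has a metric $H$ which is close to $h$ and has finite energy for $\omega_0$.
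\end{prop}
\begin{proof}
Choose $A\geq1$ with $A\omega_0\pm\theta\geq\omega_0$, and put
$$\kappa=A\omega_0+\theta,\qquad\tilde t=At-\varphi,\qquad\Phi=At+\varphi .$$
Then $\omega_0\leq\kappa\leq C\omega_0$, $dd^c\tilde t=\kappa-\omega$, $dd^c\Phi\geq\omega$ and $|\Phi|\leq\tilde t$. We apply Section \ref{dirichlet} with
$$\alpha=\kappa+\epsilon\omega,\qquad0<\epsilon\leq1 .$$
We have $\omega_0\leq\alpha\leq C\omega$. All constants below are independent of $\epsilon$ and $T$.

Every compactly supported Lipschitz function $g$ on $Y$ which vanishes on $B$ satisfies
\begin{equation}\label{sobolev}
\|g\|_{L^{2n/(n-1)}(\omega_0)}\leq C\|\nabla g\|_{L^2(\omega_0)} .
\end{equation}
Indeed, $Y$ is a minimal submanifold of projective space, so the Michael-Simon inequality \cite{MS} gives this with an additional term $C\|g\|_{L^2}$. Outside a large compact set that term is absorbed by H\"older's inequality. On the compact set it is controlled by the Poincar\'e inequality.

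\medskip
\emph{Step 1. The choice of $\epsilon$.} For a compact set $K\subset Y$, let $e(K)$ be the $\omega$-energy of $h$ on $Y\setminus K$. On $K$ we use (\ref{sobolev}). On $Y\setminus K$ we use the Cauchy-Schwarz inequality for the measure $\omega\wedge\kappa\wedge\alpha^{n-2}\leq C\omega^n$, followed by Lemma \ref{basic}(3). This gives
$$\int v\,|\Theta_h\wedge\kappa\wedge\alpha^{n-2}|\leq\Big(C_K+C\sqrt{e(K)T}\Big)\sqrt{\mathcal D(\kappa)} .$$
By Lemma \ref{basic}(1), $-M(\kappa)\leq C_K'+Ce(K)T$. Since $e(K)$ can be made arbitrarily small, there are positive numbers $\epsilon_T\to0$ such that
$$-M(\kappa)\leq\epsilon_TT\qquad\text{for all }\epsilon\in(0,1].$$
From now on we take $\epsilon=\epsilon_T$. As $M(\kappa)+\epsilon_TM(\omega)=M(\alpha)\leq0$, we get $M(\omega)\leq T$. Therefore
\begin{equation}\label{error}
-M(dd^c\tilde t)=M(\omega)-M(\kappa)\leq2T .
\end{equation}

\emph{Step 2. Bounds for $v$.} By Lemma \ref{basic}(2), $dd^cv\wedge\alpha^{n-1}\geq-f$, where $f=C|\Theta_h|_\omega\omega^n$ is integrable. Testing against $\min(v,k)$ gives $\|\nabla\min(v,k)\|_{L^2(\omega_0)}^2\leq Ck$. By (\ref{sobolev}), the $\omega_0$-volume of $\{v>k\}$ is at most $Ck^{-n/(n-1)}$. Hence $\int v\,\omega_0^n\leq C$. Testing against $\min(t,R)$ gives
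$$\int_{\{t=R\}}v\,d^ct\wedge\alpha^{n-1}\leq\int_{\{t<R\}}v\,\omega_0\wedge\alpha^{n-1}+\int\min(t,R)f .$$
The last integral is $o(R)$ by dominated convergence, and $\alpha\to\kappa$ on $\{t\leq R\}$. This proves (\ref{means}).

\medskip
\emph{Step 3. The energy.} We have $|\gamma(h)\wedge\alpha^{n-2}|\leq C|\Theta_h|_\omega^2\omega^n$. So Lemma \ref{basic}(4), (\ref{error}) and Step 2 bound $\int\tau|\Theta_H|_\alpha^2\alpha^n$. We conclude by Lemma \ref{limit}, with $\alpha_\infty=\kappa$.
\end{proof}

Finite energy is not preserved by direct images under ramified projections. We use the following weaker condition.

\begin{defi}
A bundle $(E,h)$ on $W\subset\P^n$ is of \emph{finite type} if $\gamma(h)$ has finite mass and, for all tangent vectors $\xi$,
\begin{equation}\label{type}
|\Theta_h(\xi,\bar\xi)|^2\leq|\eta(\xi,\bar\xi)|\,|dd^c\Phi(\xi,\bar\xi)| .
\end{equation}
Here $\eta$ and $dd^c\Phi$ are smooth semipositive $(1,1)$-forms of finite mass on $W$, and $|\Phi|\leq Ct$.
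\end{defi}

In this case $\Theta_h$ has finite mass. By Crofton's formula and Bertini's theorem, the restriction to almost every plane through a given point of $W$ is again of finite type.

\begin{prop}\label{change2}
Let $(E,h)$ be of finite type on $W\subset\P^2$, and let $\omega'$ be a K\"ahler metric on $W$ with $\int(\omega_0+\omega')^2<\infty$. Put $\alpha=\omega_0+\delta\omega'$. For every sufficiently small $\delta>0$, there is a metric $H$ close to $h$ which has finite energy for $\alpha$ and satisfies $\Theta_H\wedge\alpha=0$ outside a compact set.
\end{prop}
\begin{proof}
We apply Section \ref{dirichlet} with $\tilde t=t$, and put $\mathcal E=\int\tau|\Theta_H|^2_\alpha\alpha^2$. Constants are independent of $T$ and of $\delta\leq1$. By (\ref{type}) and Lemma \ref{basic}(3),
$$\int v\,|\Theta_h\wedge\omega_0|\leq\Big(\int\eta\wedge\omega_0\Big)^{1/2}\Big(\int v^2dd^c\Phi\wedge\omega_0\Big)^{1/2}\leq C\sqrt{T\mathcal D(\omega_0)} .$$
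So $-M(\omega_0)\leq CT$, and Lemma \ref{basic}(4) becomes
\begin{equation}\label{E1}
\mathcal E\leq C\Big(1+\int_{B'}v\,\omega_0^2\Big)^2 .
\end{equation}

The form $\Theta_h\wedge\alpha$ need not be integrable, so we estimate $v$ using the Laplacian of $\omega_0$. Since $\Theta_H\wedge\omega_0=-\delta\Theta_H\wedge\omega'$, we have
$$dd^cv\wedge\omega_0\geq-f,\qquad f=1_\Omega\big(|\Theta_h\wedge\omega_0|+\delta|\Theta_H\wedge\omega'|\big).$$
The Cauchy-Schwarz inequality for the measure $\delta\omega'\wedge\alpha\leq\alpha^2$ gives, for any Borel set $K$,
\begin{equation}\label{tail}
\int_K\tau f\leq\int_K|\Theta_h\wedge\omega_0|+C\Big(\delta\,\mathcal E\int_K\omega'\wedge\alpha\Big)^{1/2}.
\end{equation}
Choose a smooth function $q$ on $\P^2$ with $dd^cq\wedge\omega_0=-\omega_0^2$ outside $B$, and normalize it so that $0\leq q\leq A$ for some $A$. The function $\min(q,2A\tau)$ is superharmonic outside $B$, is non-negative on $\Omega$, and equals $q$ on $\{t\leq T/2\}$. Testing against it, we find
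$$\int_{\{t<T/2\}}v\,\omega_0^2\leq2A\int\tau f\leq C\big(1+\sqrt{\delta\mathcal E}\big).$$
With (\ref{E1}) this gives $\mathcal E\leq C(1+\delta\mathcal E)$. So for small $\delta$ the energy $\mathcal E$ is bounded, and the first inequality in (\ref{means}) holds.

For the second, let $T>2R$ and test against $\min(t,R,2R\tau)$. This function equals $\min(t,R)$ on $\{t\leq T/2\}$ and is superharmonic on $\{t>R\}$. For any $R_0\leq R$ we obtain
$$\int_{\{t=R\}}v\,d^ct\wedge\omega_0\leq\int_{\{t<R\}}v\,\omega_0^2+2R_0\int\tau f+2R\int_{\{t>R_0\}}\tau f .$$
By (\ref{tail}), the last integral tends to zero as $R_0\to\infty$, uniformly in $T$. Take $R_0=\sqrt R$ and apply Lemma \ref{limit}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We treat bundles of finite type first on the plane and then on projective space. The general case follows by projection.

\subsubsection{The projective plane}
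Here $(E,h)$ is of finite type on $W\subset\P^2$.

\begin{prop}\label{extend}
For each $a$ in a dense subset of $\mathbb R$, there are an integer $k\geq0$ and a finite dimensional space $\Gamma\subset H^0(W,E)$ such that $\Gamma|_\ell=V_\ell(a+k)$ for almost every line $\ell$ through any given point of $W$.
\end{prop}
\begin{proof}
\emph{Step 1. The metrics.} We use the notation of Section \ref{cone}. There is an ample divisor $\sum b_iD_i$ on $Z$, with positive integer coefficients, which has the same coefficient on all strict components. To get it, subtract a suitable exceptional divisor from a large multiple of the pull-back of $D$. For suitable norms and small $\epsilon>0$, the function
$$t'=-\sum b_i\log\|\sigma_i\|^2+\epsilon\sum\|\sigma_i\|^{2/N}$$
defines an orbifold K\"ahler metric $\omega'=dd^ct'$. Let $H$ be given by Proposition \ref{change2}, with $\delta^{-1}$ an integer. After rescaling we may write $\alpha=dd^ct''$, where $t''=\delta^{-1}t+t'$. The logarithmic poles of $t''$ have integer coefficients, with a common value $b$ on the strict components. For an integer $j>0$ and real numbers $a_i$, consider
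$$H_1=He^{-jt''}\prod\|\sigma_i\|^{2a_i},$$
where $a_i=a$ on all strict components. Put $k=jb$.

The limit exponents of $H_1$ along $D_i$ are those of $H$ translated by $\pm a_i$. We require them to be at distance at least $6m/N$ from $\Z$. This excludes, for $a$ and for each remaining $a_i$, a subset of $\mathbb R/\Z$ of measure at most $C/N$. The constant depends only on the rank, on $m$ and on the number of bidiscs, and not on $N$ or $H$. So as $N$ varies, a dense set of values of $a$ is allowed. Fix such a choice. Tensoring with $\O(-1)$ does not change the limit exponents, and tensoring with $\Lambda^{0,2}$ changes them by $\pm1/N$. Hence, with $G=(E,H_1)\otimes\O(-1)$, both $(E,H_1)$ and $G\otimes\Lambda^{0,2}$ are non-resonant.

Let $\Gamma$ be the space of $L^2$ holomorphic sections of $(E,H_1)$. The mean curvature of $H_1$ is bounded, so Proposition \ref{agmon} gives $\sup|s|\leq C\|s\|$ on $\Gamma$. As the volume is finite, $\Gamma$ is finite dimensional.

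On almost every line through a given point, the curvature of $H$ is square integrable in the coordinate $\zeta$ at each puncture. The potentials $P$ are then bounded. By Lemma \ref{lines}(1), $V_\ell(a+k)$ is exactly the space of $H_1$-bounded holomorphic sections on $\ell\cap W$. In particular $\Gamma|_\ell\subset V_\ell(a+k)$.

\medskip
\emph{Step 2. For large $j$, every $\bp$-closed $f\in L^2(W,G\otimes\Lambda^{0,1})$ equals $\bp u$ for some $u\in L^2$.} The curvature form of $G$ is $j\alpha+\Theta'$, where $\Theta'\in L^2$ has bounded mean curvature and is independent of $j$. For a compactly supported $(0,1)$-form $\phi$, put $Q(\phi)=\|\bp\phi\|^2+\|\bp^*\phi\|^2$. The Bochner-Kodaira and Weitzenb\"ock formulas give
$$Q(\phi)\geq cj\|\phi\|^2-\int V|\phi|^2,\qquad Q(\phi)\geq c\|\nabla\phi\|^2-\int V|\phi|^2,$$
with $V=C(1+|\Theta'|)$. No term in $j$ appears in the second formula. Indeed, on $(0,q)$-forms the contribution of $j\alpha$ to it is proportional to $2q-n$, which vanishes here. By (\ref{form}), $Q$ is coercive on $\mathcal H$ for large $j$. So there is $\phi\in\mathcal H$ with $\Box\phi=f$ on $W$.

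The form $\psi=\bp\phi$ is in $L^2$ and satisfies $\Box\psi=0$, so it is smooth on $W$. On $(0,2)$-forms we have $\Box=c\nabla^*\nabla+A$, where $A$ involves only the mean curvature of $G$ and the scalar curvature of $\alpha$. So $A$ is bounded, and it is positive for large $j$. By Proposition \ref{agmon}, $\psi\in\mathcal H$. Integration by parts now gives $\psi=0$, and we may take $u=\bp^*\phi$.

\medskip
\emph{Step 3. Extension from a line.} Near a puncture of a general line of the given pencil, take orbifold coordinates $(\zeta,w)$ in which the lines of the pencil are the level sets of $w$. By Lebesgue's differentiation theorem, for almost every $w_0$ the curvature $F$ of $H_1$ satisfies
\begin{equation}\label{lebesgue}
\int_{\{|w-w_0|<\lambda\}}|F|^2\leq C\lambda^2\qquad\text{for all small }\lambda .
\end{equation}
Let $\ell$ be a line with this property at each puncture, and translate so that $w_0=0$. Let $s_0$ be a bounded holomorphic section on $\ell\cap W$. Near a puncture, extend it by parallel transport along the rays in the $w$-plane. The extension $\tilde s$ is bounded. The formula for a connection in radial gauge gives
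$$|\bp\tilde s|(\zeta,w)\leq C|w|\int_0^1|F|(\zeta,\lambda w)\,d\lambda .$$
By (\ref{lebesgue}), the $L^2$ norm of $|F|(\zeta,\lambda w)$ is bounded independently of $\lambda$. So $\bp\tilde s/w\in L^2$.

Along the rest of $\ell$, take local holomorphic extensions, and patch all the extensions by a partition of unity. Let $l\in H^0(\O(1))$ define $\ell$. Two local extensions differ by $O(|l|)$ on their overlap. So we obtain a bounded smooth extension $\tilde s$ to $W$ such that $f=\bp\tilde s/l$ is in $L^2$ and is locally bounded on $W$. The form $f$ is closed off $\ell$. Being locally bounded, it is closed on $W$. Solve $\bp u=f$ by Step 2. Then $u$ is continuous, so $\tilde s-lu$ belongs to $\Gamma$ and restricts to $s_0$.
\end{proof}

For the next statement, and in any dimension, fix $x\in W$. Choose affine coordinates centered at $x$ and a holomorphic frame of $E$ near $x$. Let $\ell_y$ be the line $u\mapsto u(1,y)$, for $y\in\C^{n-1}$. We identify a section on $\ell_y\cap W$ with its Taylor series in $u$. A section defined near $x$ gives a series
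\begin{equation}\label{taylor}
\sum_{\nu\geq0}c_\nu(y)u^\nu,\qquad c_\nu\text{ a polynomial of degree at most }\nu .
\end{equation}

\begin{cor}\label{rational}
Let $n=2$. For every $a\in\mathbb R$ there are finitely many moderate sections $s_i$ and rational functions $R_{ji}$ such that, for almost every $y$, the sections $\sum_iR_{ji}(y)s_i|_{\ell_y}$ form a basis of $V_{\ell_y}(a)$.
\end{cor}
\begin{proof}
First let $a$, $k$ and $\Gamma$ be as in Proposition \ref{extend}. The elements of $\Gamma$ are moderate. Choose a maximal subset $\{s_i\}\subset\Gamma$ whose series (\ref{taylor}) are independent over $\C(y)$. It restricts to a basis of $V_{\ell_y}(a+k)$ for almost every $y$.

An element $s$ of this space lies in $V_{\ell_y}(a)$ if and only if $(g/\sigma^k)s\in V_{\ell_y}(a+k)$ for every monomial $g$ of degree $k\deg\sigma$. Expand $s$ and these products in the basis, and compare Taylor coefficients. We obtain a linear system in finitely many unknowns, whose coefficients are polynomials in $y$. Outside a finite set of $y$, its solutions are spanned by the specializations of its solutions over $\C(y)$. This proves the statement for a dense set of $a$.

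For general $a$, take $a_i\downarrow a$ in this set. The spaces $V_{\ell_y}(a_i)$ decrease to $V_{\ell_y}(a)$. Their dimensions are finite and almost everywhere independent of $y$. So for some fixed $i$ we have $V_{\ell_y}(a)=V_{\ell_y}(a_i)$ almost everywhere.
\end{proof}

\subsubsection{Projective space}
Now $(E,h)$ is of finite type on $W\subset\P^n$. We need a measurable form of the classical theorem on separately rational functions.

\begin{lem}\label{separate}
Let $f$ be a measurable function on $\C^d$ which, on almost every line, agrees almost everywhere with a rational function. Then $f$ agrees almost everywhere with a rational function.
\end{lem}
\begin{proof}
Choose coordinates such that the hypothesis holds for almost every line parallel to each axis. We use induction on $d$ under this weaker assumption. Write the variable as $(y',w)$. On a set $K$ of $y'$ of positive measure, the degree of $f(y',\cdot)$ is at most some $k$. By induction and Fubini's theorem, we can choose distinct $w_0,\dots,w_{2k}$ such that each $f(\cdot,w_i)$ is rational and, for almost every $y'$, gives the value at $w_i$ of the rational function $f(y',\cdot)$.

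The linear equations $p(w_i)=f(\cdot,w_i)q(w_i)$ have a non-zero solution $p,q\in\C[y'][w]$ of degree at most $k$ in $w$, and necessarily $q\neq0$. Counting zeros shows that $f=p/q$ almost everywhere on $K\times\C$. For almost every $w$, both sides are rational in $y'$. So they agree almost everywhere.
\end{proof}

\begin{prop}\label{sections}
Given $x\in W$ and $a\in\mathbb R$, there are an integer $p\geq0$ and finitely many moderate sections whose restrictions span $u^pV_{\ell_y}(a)$ for almost every $y$.
\end{prop}
\begin{proof}
Lines $\Lambda\subset\C^{n-1}$ correspond to planes through $x$, and Corollary \ref{rational} applies to almost all of them. In particular $V_{\ell_y}(a)$ is finite dimensional for almost every $y$. Order the scalar Taylor coefficients by degree and then by component, and let
$$e_j(y)=\sum_\nu c_{j\nu}(y)u^\nu$$
be the reduced echelon basis of $V_{\ell_y}(a)$. The set of pairs $(y,s)$ with $s\in V_{\ell_y}(a)$ is a Suslin set, because the growth condition in Lemma \ref{disc} is Borel. So the pivot positions and the $c_{j\nu}$ are Lebesgue measurable in $y$.

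On almost every $\Lambda$, the pivots are almost everywhere constant, and each $e_j$ is a combination, with rational coefficients, of moderate sections on the corresponding plane. By (\ref{taylor}), there are a non-zero polynomial $q_\Lambda$ and an integer $p_\Lambda$ such that every $q_\Lambda c_{j\nu}|_\Lambda$ is a polynomial of degree at most $\nu+p_\Lambda$. It follows that the pivots are almost everywhere constant on $\C^{n-1}$. By Lemma \ref{separate}, the $c_{j\nu}$ are rational.

Let $q_k$ be the least common denominator of the $c_{j\nu}$ with $\nu\leq k$. Choose one $\Lambda$ as above which also satisfies the following countably many generic conditions. The $c_{j\nu}$ agree with their rational representatives almost everywhere on $\Lambda$. Restriction to $\Lambda$ preserves the degrees of all $q_k$ and $q_kc_{j\nu}$ with $\nu\leq k$. Each $q_k|_\Lambda$ is still the least common denominator. Then $\deg q_k\leq\deg q_\Lambda$ for all $k$. So the $q_k$ stabilize to a polynomial $q$, and $\deg(qc_{j\nu})\leq\nu+p$ for some $p$. Consequently
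$$s_j=\sum_\nu u^{\nu+p}\,q(y)c_{j\nu}(y)$$
is a formal power series in the affine coordinates $(u,uy)$.

This series converges on almost every line. So $|qc_{j\nu}|\leq A^{\nu+1}$ for all $\nu$ on a compact set of positive measure, for some $A$. By the Bernstein-Walsh inequality, $s_j$ converges near $x$.

The germ $s_j$ extends holomorphically to $\ell\cap W$ for almost every line $\ell$ through $x$. Every point of $W$ is joined to $x$ by a path in some $\ell\cap W$. Cover this path by a chain of discs, and apply Hartogs's lemma on radii of convergence to the neighboring lines. Its proof uses Fatou's lemma, so it needs the hypothesis only for almost every line. This continues $s_j$ to a neighborhood of the path. The local continuations agree on almost every line, so they define $s_j\in H^0(W,E)$.

On almost every plane through $x$, the section $s_j$ is a rational combination of moderate sections. Hence it has finite order on almost every line in that plane. By Fubini's theorem, $s_j$ is moderate.
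\end{proof}

\begin{thm}\label{affine}
Let $(E,h)$ be of finite type on $W$. Then $E$ has an algebraic structure whose regular sections over $W$ are the moderate sections. Moreover, for each moderate $s$ and each $x\in W$, there is $a$ such that $s|_\ell\in V_\ell(a)$ for almost every $\ell$ through $x$.
\end{thm}
\begin{proof}
The moderate sections form a module $\mathcal M(E)$ over $\C[W]$, and $E^*$ is also of finite type. Apply Proposition \ref{sections} to all integers $a$, and use Lemma \ref{lines}(2). We see that for almost every $\ell$ through $x$, the modules $\mathcal M(E)$ and $\mathcal M(E^*)$ generate $E$ and $E^*$ at every point of $\ell\cap W$ other than $x$.

The pairing of two moderate sections is meromorphic at the punctures of almost every line. Expand it in a Laurent series along a pencil, near a general point of $D$. The coefficients below some fixed degree vanish on a set of positive measure, hence identically. So the pairing lies in $\C[W]$.

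Pairing with $\rk E$ generically independent elements of $\mathcal M(E^*)$ embeds $\mathcal M(E)$ in a free module of rank $\rk E$. So $\mathcal M(E)$ defines a coherent algebraic sheaf $\mathcal F$, and $\mathcal F^{\rm an}\to E$ is injective. This map is an isomorphism outside the algebraic set $\Sigma$ on which the pairing between $\mathcal M(E)$ and $\mathcal M(E^*)$ has rank less than $\rk E$. Almost every line through a point $x\notin\Sigma$ misses $\Sigma$. Thus $\Sigma$ has codimension at least two, and $(\mathcal F^{**})^{\rm an}=E$. A section of $\mathcal F^{**}$ becomes moderate after multiplication by a non-zero polynomial, so it is itself moderate. This proves the first statement.

For large $a$, the sections in Proposition \ref{sections} generate $E$ generically, and their orders are at most $a+p$ on almost every line through $x$. Any moderate section is a combination of them with rational coefficients. This proves the second statement.
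\end{proof}

\subsubsection{General case}
We return to the setting of Theorem \ref{thm2}. Let $\pi:X\to\P^n$ be a general linear projection. It is finite. Since $X$ is normal, it is \'etale at the general point of each divisor contained in $X\setminus U$. Choose $D$ containing $\pi(X\setminus U)$ and the branch locus, and put $Y=\pi^{-1}(W)$. By Bertini's theorem, the sets $Y$ obtained in this way cover $U$.

\medskip
\emph{Step 1. An algebraic structure on $Y$.} Let $H$ be given by Proposition \ref{change}. Give $\pi_*E$ the metric $\pi_*H$ obtained by summing over the sheets. Write $t$ and $\omega_0$ for the objects on $Y$, and $\omega_{FS}$ for the Fubini-Study form of $\P^n$. Since $\pi^*\omega_{FS}\leq C\omega_0$, the form $\gamma(\pi_*H)=\pi_*\gamma(H)$ has finite mass. Also (\ref{type}) holds with
$$\eta=C\pi_*\big(|\Theta_H|^2_{\omega_0}\omega_0\big),\qquad\Phi=\pi_*t .$$
So $(\pi_*E,\pi_*H)$ is of finite type.

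The exhaustion function of $Y$ differs from the pull-back of that of $W$ by a smooth function on $X$. Hence $\pi_*h$ and $\pi_*H$ are close. The curvature of $h$ is dominated by $\chi=C|\Theta_h|_\omega\,\omega$, which has finite mass. By Lemma \ref{lines}, the two metrics define the same orders and the same moderate sections. These sections form a module over $\C[Y]$. So Theorem \ref{affine} gives an algebraic structure on $E|_Y$. Its regular sections are those which have finite order, for $h$, at all punctures of almost every curve $\pi^{-1}(\ell\cap W)$.

\medskip
\emph{Step 2. The area of a regular section.} For a regular section $s$ on $Y$, put $\phi_s=\log(1+|s|^2_h)$. Then $dd^c\phi_s+\chi\geq0$. We claim that
\begin{equation}\label{area}
\int_Y(dd^c\phi_s+\chi)\wedge\pi^*\omega_{FS}^{n-1}<\infty .
\end{equation}
Fix $x\in W$. By Theorem \ref{affine}, at the punctures of almost every line through $x$ we have $\langle\pi_*\phi_s\rangle_r\leq(C+o(1))|\log r|$, with $C$ independent of the line. By Jensen's formula, the integrals $\int_{\ell\cap W}dd^c\pi_*\phi_s$ are uniformly bounded above. Averaging over the lines gives (\ref{area}) with $\beta_x$ in place of $\omega_{FS}$. For points $x_0,\dots,x_n\in W$ in general position, $\sum\beta_{x_i}^{n-1}\geq c\,\omega_{FS}^{n-1}$ near $D$. The claim follows.

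\medskip
\emph{Step 3. Gluing.} Let $(\pi',Y')$ be a second choice, and suppose first that $Y'\subset Y$. We show that $s$ is regular for the second structure. The punctures of a general curve $\pi'^{-1}(\ell)\cap Y'$ lie at general points of the divisors $\Delta\subset X\setminus Y'$. There are two cases.
\begin{itemize}
\item Suppose $\Delta\subset X\setminus U$. Then $\pi$ is \'etale at the general point of $\Delta$, so (\ref{area}) shows that $dd^c\phi_s$ has finite mass near this point. By Crofton's formula and Lemma \ref{disc}, $s$ has finite order there on almost every curve $\pi'^{-1}(\ell)$.
\item Suppose $\Delta$ meets $U$. Then $(E,h)$ is smooth at the general point of $\Delta$, and $s$ is meromorphic there on almost every curve $\pi^{-1}(\ell)$. The Laurent series argument in Theorem \ref{affine} shows that $s$ is meromorphic along $\Delta\cap U$. So again it has finite order on almost every curve $\pi'^{-1}(\ell)$.
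\end{itemize}
Hence the two structures agree on $Y'$. For arbitrary choices, we compare both with a third one whose open set lies in $Y\cap Y'$. The identity map between the two structures is then rational and biholomorphic on $Y\cap Y'$, so it is an algebraic isomorphism. The structures therefore glue to an algebraic structure on $E$ over $U$.

\medskip
\emph{Step 4. The regular sections.} Let $s$ be holomorphic on a Zariski open set $U'\subset U$. For any general $\pi$ we may choose $Y\subset U'$. If $s$ has finite area, then it has finite order on almost every curve $\pi^{-1}(\ell\cap W)$. So it is regular on $Y$, and hence on $U'$. Conversely, a regular section satisfies (\ref{area}) for every general $\pi$. By compactness, there are finitely many general projections with $\sum\pi_i^*\omega_{FS}^{n-1}\geq c\,\omega_X^{n-1}$ on $X_{\rm reg}$. So $s$ has finite area. This completes the proof of Theorems \ref{thm2} and \ref{main}. \qed

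\subsection{Discussion and examples}\label{examples}
The description of the regular sections in Step 1 above shows that the algebraic structure is functorial. A holomorphic homomorphism between finite energy bundles whose norm has polynomial growth preserves sections of finite order, so it is algebraic. In particular, a unitary gauge equivalence class of integrable finite energy connections determines an algebraic bundle up to isomorphism.

The hypotheses cover the usual singular and complete metrics of finite volume.

\begin{cor}
Every integrable unitary connection of finite energy on $U$, and in particular every finite energy Hermitian-Yang-Mills connection, defines an algebraic vector bundle in each of the following cases.
\begin{enumerate}
\item[(1)] $X$ is smooth, $X\setminus U$ is a normal crossing divisor, and $\omega$ has Poincar\'e or conical singularities, with angles at most $2\pi$, along its components.
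\item[(2)] $X$ is any normal projective variety and $\omega=\omega_X$.
\item[(3)] $(X,\Delta)$ is a projective klt pair, $\omega$ is a singular K\"ahler-Einstein metric on it, and $U\subset X_{\rm reg}\setminus\Delta$.
\end{enumerate}
\end{cor}
\begin{proof}
Only (3) needs comment. Such a metric has bounded potentials and finite volume, and it satisfies $\omega\geq c\,\omega_X$ by \cite[Theorem 1.1]{KE}.
\end{proof}

We end with two examples on $U=(\C^*)^2\subset\P^1\times\P^1$. Every algebraic line bundle on $U$ is trivial, whereas $H^2(U,\Z)=\Z$.

\medskip\noindent
\textbf{Example 1.} Let $\omega$ be the product Fubini-Study metric. The closed real $(1,1)$-form
$$\Theta=\frac1{4\pi^2}\,{\rm Re}\Big(\frac{dz}z\wedge\frac{d\bar w}{\bar w}\Big)$$
has integral one over $\{|z|=|w|=1\}$. So it is the curvature form of a Hermitian holomorphic line bundle, which is topologically non-trivial and hence has no algebraic structure. Near the origin $|\Theta|$ is comparable to $|zw|^{-1}$, and the other three corners are similar. Thus the curvature is in $L^p$ for every $p<2$.

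\medskip\noindent
\textbf{Example 2.} By a classical example of Serre, $U$ is biholomorphic to the complement of a section in a ruled surface over an elliptic curve. Let $\omega$ be the restriction of a K\"ahler metric on this surface, and let $(E,h)$ be the pull-back of a Hermitian line bundle of degree one on the curve. The volume is finite and the curvature is bounded. But $c_1(E)\neq0$, so $E$ is not algebraic on $(\C^*)^2$. Hence the lower bound in (\ref{metric}) cannot be omitted.

\end{document}
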